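\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{unif}{Uniformization Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exm}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hb}{\overline H}
\newcommand{\Si}{\Sigma}

\begin{document}
\title[The recognition of $B$-groups]{A converse to ``half lives, half dies'' and the recognition of $B$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

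\begin{abstract}
If a closed surface is null-homologous in a finitely generated group $G$, then at most half of its first $L^2$-cohomology is restricted from $G$. We show that when exactly half is, the surface, with any prescribed conformal structure, is the conformal boundary of a finite family of Kleinian subgroups of $G$. We assume no duality, curvature, linearity or finite presentability. For a residually finite group it is enough that half of the homology of the surface survives in finite covers.

This gives an $L^2$-cohomological characterization of the torsion-free convex cocompact Kleinian groups of infinite covolume, and hence of the $B$-groups which do not contain $\Z\times\Z$. The proof rests on a uniformization theorem for maximal isotropic spaces of finite energy functions on a possibly disconnected Riemann surface.
\end{abstract}

\keywords{$3$-manifold group, $B$-group, Kleinian group, $L^2$-cohomology, Dirichlet function}
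\subjclass[2020]{Primary: 57K32, 20J06. Secondary: 30F40, 20F65.}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{$B$-group} is a group with a finite index subgroup isomorphic to $\pi_1(M)$, where $M$ is a compact orientable irreducible $3$-manifold whose boundary is nonempty, incompressible, and made of surfaces of genus at least two. Roushon singled out this class in \cite{R1}, where he reduced to it the Fibered Isomorphism Conjecture for Haken $3$-manifold groups. The conjecture is now known for all $3$-manifold groups (\cite{R2}, \cite{BFL}, \cite{ELPUW}).

In high dimensions the isomorphism conjectures are the main tool for deciding which groups come from aspherical manifolds. In dimension three they do not decide this, and Wall's problem of recognizing $3$-manifold groups homologically is open (see \cite{Hi}). The known recognition theorems start from a great deal of structure. One kind, used in \cite{R1}, assumes Poincar\'e duality and a map onto $\Z$ with finitely generated kernel, and reduces to the classification of $PD_2$-groups (\cite{EM}, \cite{EL}). Another kind assumes that the group is word hyperbolic and prescribes its boundary. To this kind belong Cannon's conjecture, of which a proof has recently been announced in \cite{O}, and the results on planar boundaries in \cite{KK} and \cite{Ha}.

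We start instead from an elementary property of a compact oriented $3$-manifold: half of the first homology of the boundary lives in the manifold and half of it dies. The same holds with $\ell^2$ coefficients. We prove that in this form the property forces the existence of a $3$-manifold. More precisely, let a closed surface be null-homologous in an arbitrary finitely generated group $G$. We show that at most half of its first $L^2$-cohomology comes from $G$, and that in the case of equality $G$ contains Kleinian groups whose conformal boundary is the given surface. One more condition, saying that the surviving half does not split, characterizes the case where $G$ itself is the Kleinian group. This characterizes the $B$-groups without $\Z\times\Z$. The statement has the shape of Goldman's theorem \cite{G}, in which equality in the Milnor--Wood inequality forces a representation to be discrete and faithful. Here, however, no representation is given in advance.

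The $L^2$-Betti numbers of $3$-manifolds were computed in \cite{LL}. Lagrangian subspaces attached to the ends of a hyperbolic $3$-manifold occur in \cite{Lo}. The $L^2$-homology of a surface or subgroup relative to the ambient group has been used to detect tautness \cite{Her} and to study splittings of groups \cite{JKS}. We know of no earlier published result which produces a Kleinian group from such data alone.

The analytic tools are classical. Functions of finite energy on $G$ play the role of Royden's algebra \cite{SN}. They supply a Lagrangian boundary condition for the $\bar\partial$-equation on a covering of the surface, like the behavior spaces of \cite{Sh}. The solution with one simple pole is univalent by an area argument, in the tradition of Koebe and of \cite{AB}. Compare also Maskit's work on planar coverings \cite{M1}. The additional point is that our boundary condition is closed under nonlinear substitution. For this reason the solutions for different poles differ by M\"obius transformations, even on a disconnected covering, and the deck group becomes a Kleinian group.

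We should say plainly what is not proved. We do not solve Wall's problem for closed manifolds, and we obtain no new case of the isomorphism conjecture. When the surviving half does split, we do not show that the Kleinian subgroups are geometrically finite; see the Problem in Section \ref{statements}.

\section{Surfaces in groups and related results}\label{prelim}

Throughout, $G$ is a finitely generated group and $\Si$ is a nonempty closed oriented surface, possibly disconnected. A map $\iota:\Si\to BG$ determines a covering $Y\to\Si$. The group $G$ acts freely on $Y$ from the left, with quotient $\Si$. In general $Y$ has infinitely many components.

\begin{defn}
We call $\Si$ a \emph{surface in $G$} if no component of $Y$ is compact, that is, if the fundamental group of each component of $\Si$ has infinite image in $G$. It is \emph{bounding} if $\iota_*[\Si]=0$ in $H_2(G;\Q)$.
\end{defn}

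We use complex coefficients and write $\Hb$ for reduced cohomology. The Hilbert $G$-module $\Hb^1(\Si;\ell^2G)$ is the reduced $\ell^2$-cohomology $\Hb^1_{(2)}(Y)$ of a lifted triangulation. It is the Hilbert sum of the cohomologies of the components of $Y$. For a surface in $G$ the groups in degrees $0$ and $2$ vanish, so
$$\dim_G\Hb^1_{(2)}(Y)=-\chi(\Si).$$
Let $L(\Si)$ be the closure of the image of
$$\iota^*:\Hb^1(G;\ell^2G)\to\Hb^1_{(2)}(Y),$$
and put $r(\Si)=\dim_GL(\Si)$.

\begin{defn}
A bounding surface in $G$ is \emph{extremal} if $r(\Si)=-\chi(\Si)/2$. A union $Y'$ of components of $Y$ \emph{splits} $L(\Si)$ if the projection of $\Hb^1_{(2)}(Y)$ onto $\Hb^1_{(2)}(Y')$ maps $L(\Si)$ into itself. The surface is \emph{indecomposable} if only $\emptyset$ and $Y$ split $L(\Si)$.
\end{defn}

The following well-known fact is the $L^2$ form of ``half lives, half dies''.

\begin{prop}\label{half}
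Let $M$ be a compact connected oriented $3$-manifold such that $\partial M$ is a surface in $\pi_1(M)$. Then $\partial M$ is extremal.
\end{prop}

\begin{proof}
With coefficients in $\ell^2\pi_1(M)$, the sequence
$$\Hb^1(M)\to\Hb^1(\partial M)\to\Hb^2(M,\partial M)$$
is weakly exact. Poincar\'e duality identifies the second map with the adjoint of the first. So the two maps have the same rank, and their ranks add up to $-\chi(\partial M)$.
\end{proof}

A function $f:G\to\C$ is a \emph{Dirichlet function} if
$$\sum_{g\in G}|f(gs)-f(g)|^2<\infty\quad\text{for every }s\in G.$$
The space $D(G)$ of such functions is invariant under left translation. For $f\in D(G)$ the formula $c(s)(g)=f(gs)-f(g)$ defines a cocycle with values in the right regular representation. Every such cocycle $c$ arises in this way, from $f(g)=c(g)(1)$.

We use the following standard results. The dimension $\dim_G$ is faithful, is additive on weakly exact sequences, and is continuous along decreasing sequences of finite dimensional modules. The $L^2$-cohomology sequence of a finite pair is weakly exact (\cite{Lu2}, Theorems 1.12 and 1.21).

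\begin{lemma}[\cite{D}; \cite{Lu2}, Chapter 1]\label{hodge}
Lift a Riemannian metric and a smooth triangulation from $\Si$ to $Y$. Let $\cB$ be the $L^2$-closure of $dC_c^\infty(Y)$, and let $\cH$ be the space of square integrable harmonic $1$-forms. The space of square integrable $1$-forms is the orthogonal sum $\cB\oplus\cH\oplus{*\cB}$, and the closed ones form $\cB\oplus\cH$. Taking the harmonic part of the Whitney form of a cocycle gives a $G$-isomorphism $\Hb^1_{(2)}(Y)\to\cH$.
\end{lemma}

\begin{lemma}[\cite{Lu1}]\label{approx}
Let $G_1\supset G_2\supset\cdots$ be finite index normal subgroups of $G$ with trivial intersection. The $L^2$-Betti numbers of a finite free $G$-$CW$-pair $(X,A)$ are the limits of $b_k(X/G_i,A/G_i)/[G:G_i]$.
\end{lemma}

A \emph{Kleinian group} is a discrete subgroup $H$ of $PSL_2(\C)$, not necessarily finitely generated. Its domain of discontinuity in $\Ch$ is denoted by $\Omega(H)$, and $\Omega(H)/H$ is its \emph{conformal boundary}. If $H$ is torsion free, then
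$$N(H)=(\mathbb H^3\cup\Omega(H))/H$$
is an orientable, irreducible, aspherical $3$-manifold. The group $H$ is \emph{convex cocompact} if $N(H)$ is compact. We need Thurston's theorem only to translate our results into topological language.

\begin{thm}[Thurston; see \cite{K}]\label{thurston}
Let $M$ be a compact connected orientable irreducible $3$-manifold with nonempty boundary. If $\pi_1(M)$ does not contain $\Z\times\Z$, then $M$ is homeomorphic to $N(H)$ for a convex cocompact Kleinian group $H$.
\end{thm}

\section{Statement of the Uniformization Theorem: spaces of finite energy functions}\label{unifsection}

No group appears in this section. Let $Y$ be a Riemann surface with countably many components. The Hilbert space $L^2(Y)$ of square integrable complex $1$-forms and the operator $*$ depend only on the conformal structure.

\begin{defn}
A complex vector space $\cA$ of functions $u\in W^{1,2}_{loc}(Y)$ with $du\in L^2(Y)$ is \emph{admissible} if the following hold.
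\begin{itemize}
\item[(A1)] $\cA$ contains all $W^{1,2}$ functions of compact support.
\item[(A2)] If $u\in\cA$, and $F:\C\to\C$ is smooth in the real sense with bounded first derivatives, then $F\circ u\in\cA$.
\item[(A3)] $\int_Ydu\wedge dv=0$ for all $u,v\in\cA$.
\end{itemize}
\end{defn}

By (A2) an admissible space contains the constants and is closed under complex conjugation. Let $\cL$ be the closure of $d\cA$ in $L^2(Y)$. By (A3), $\cL$ is orthogonal to $*\cL$. We call $\cA$ \emph{maximal} if $L^2(Y)=\cL\oplus{*\cL}$. A form defined on a union of components of $Y$ is always extended by zero.

\begin{unif}
Let $\cA$ be a maximal admissible space on $Y$. Then there is a partition of $Y$ into unions of components, called blocks, and for each block $O$ there is a family of injective holomorphic maps $z:O\to\Ch$, called charts, with the following properties.
\begin{enumerate}
\item The charts of $O$ form one orbit under composition with M\"obius transformations, and $\Ch-z(O)$ has measure zero.
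\item $\cL$ is the closed span of the forms $d(F\circ z)$, where $z$ is a chart of a block and $F:\Ch\to\C$ is smooth.
\item Let $Y'$ be a union of components. Multiplication by its characteristic function preserves $\cL$ if and only if $Y'$ is a union of blocks.
\item A conformal automorphism of $Y$ which preserves $\cL$ permutes the blocks and the charts.
\end{enumerate}
\end{unif}

\begin{rem}\label{converse}
If $Y$ is an open subset of $\Ch$ of full measure, then the restrictions of the functions in $W^{1,2}(\Ch)$ form a maximal admissible space. So the theorem describes all the spaces $\cL$ which occur.
\end{rem}

\section{Statements of theorems and proofs of basic results: extremal surfaces and $B$-groups}\label{statements}

We first attach an admissible space to a bounding surface $\Si$ in $G$. Choose a conformal structure on $\Si$ compatible with the orientation, a metric in the conformal class, and a smooth triangulation, and lift them to $Y$. Choose an equivariant map $\lambda$ from the vertices of $Y$ to $G$. For $f\in D(G)$ let $\tilde f$ be the function which equals $f\circ\lambda$ on the vertices and is affine on each triangle.

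As $xx'$ runs over the edges of $Y$, the element $\lambda(x)^{-1}\lambda(x')$ takes finitely many values. Hence the oscillations of $\tilde f$ on the triangles are square summable, and $d\tilde f\in L^2(Y)$. Put
$$\cA=\{\tilde f+w\ :\ f\in D(G),\ w\in W^{1,2}(Y)\}.$$
This space is $G$-invariant and does not depend on $\lambda$.

\begin{prop}\label{basic}
Let $\Si$ be a bounding surface in $G$.
\begin{enumerate}
\item $\cA$ is admissible.
\item Under the isomorphism of Lemma \ref{hodge}, $\cL=\cB\oplus L(\Si)$.
\item $r(\Si)\leq-\chi(\Si)/2$, with equality if and only if $\cA$ is maximal.
\end{enumerate}
\end{prop}

\begin{proof}
Condition (A1) is clear. For (A2) let $u=\tilde f+w$. Then $F\circ f\in D(G)$, and the function $w'=F\circ u-\widetilde{F\circ f}$ has $dw'\in L^2(Y)$ by the chain rule. On a triangle $\sigma$ with a vertex $x$, compare both terms of $w'$ with $F(f(\lambda(x)))$. This gives
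$$|w'|\leq C\bigl(|w|+\operatorname{osc}_\sigma\tilde f\bigr)\quad\text{on }\sigma,$$
where $C$ depends only on $F$. So $w'\in W^{1,2}(Y)$.

We turn to (A3). Since $Y$ is complete, $C_c^\infty(Y)$ is dense in $W^{1,2}(Y)$. Thus $dw\in\cB$, and $dw$ pairs to zero with every closed square integrable form. It remains to treat $d\tilde f\wedge d\tilde h$ for $f,h\in D(G)$. Its integral over an oriented triangle whose vertices have labels $g_0,g_1,g_2$ is
$$a(g_0,g_1,g_2)=\frac12\det\begin{pmatrix}f(g_1)-f(g_0)&f(g_2)-f(g_0)\\ h(g_1)-h(g_0)&h(g_2)-h(g_0)\end{pmatrix}.$$
The function $a$ is the coboundary of $\frac12(f(g_0)h(g_1)-f(g_1)h(g_0))$, so it is an alternating cocycle. By the Cauchy--Schwarz inequality the series
$$c(g_0,g_1,g_2)=\sum_{g\in G}a(gg_0,gg_1,gg_2)$$
converges absolutely. It is an invariant homogeneous cocycle, and so defines a class in $H^2(G;\C)$. The map $\lambda$ extends to an equivariant map $Y\to EG$, which represents $\iota$. Therefore
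$$\int_Yd\tilde f\wedge d\tilde h=\langle[c],\iota_*[\Si]\rangle=0.$$
This proves (1).

The space $\cL$ consists of closed forms and contains $\cB$. So it is the sum of $\cB$ and the closure of the harmonic parts of the forms $d\tilde f$. The cocycle of $G$ defined by $f$ pulls back to the simplicial cocycle $\delta(f\circ\lambda)$, whose Whitney form is $d\tilde f$. This proves (2).

By (A3), $L(\Si)$ and $*L(\Si)$ are orthogonal submodules of $\cH$. Each has dimension $r(\Si)$, and $\cH$ has dimension $-\chi(\Si)$. Since the dimension is faithful, (3) follows from (2) and Lemma \ref{hodge}.
\end{proof}

We can now state the main result.

\begin{main}
Let $\Si$ be an extremal surface in a finitely generated group $G$. Then $Y$ has a $G$-invariant partition into unions of components, called blocks, with the following properties.
\begin{enumerate}
\item A union of components of $Y$ splits $L(\Si)$ if and only if it is a union of blocks.
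\item Let $O$ be a block with stabilizer $G_O$. For every conformal structure on $\Si$ there are a discrete faithful representation $\rho:G_O\to PSL_2(\C)$ and an equivariant conformal isomorphism of $O$ onto $\Omega(\rho(G_O))$. The limit set has measure zero.
\item If $G$ is torsion free, let $N$ be the disjoint union of the manifolds $N(\rho(G_O))$, one for each orbit of blocks. Then $\partial N=\Si$, and $\iota$ extends to a map $N\to BG$ which is $\pi_1$-injective on each component.
\end{enumerate}
\end{main}

The subgroups $G_O$ can be proper (Section \ref{examples}). When there is a single block we get a complete characterization.

\begin{thm}\label{recognition}
Let $G$ be finitely generated and torsion free, and let $\Si$ be a surface in $G$. The following are equivalent.
\begin{itemize}
\item[(a)] $\Si$ is bounding, extremal and indecomposable.
\item[(b)] $G$ is isomorphic to a convex cocompact Kleinian group in such a way that $\iota$ becomes, up to homotopy, the inclusion of the oriented boundary $\partial N(G)\subset N(G)$.
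\end{itemize}
\end{thm}

\begin{thm}\label{bgroups}
A group is a $B$-group not containing $\Z\times\Z$ if and only if it has a finitely generated torsion-free subgroup $G$ of finite index, with an indecomposable extremal surface in $G$ whose components are $\pi_1$-injective and of genus at least two.
\end{thm}

For residually finite groups, extremality can be checked with ordinary homology.

\begin{thm}\label{finite}
Let $\Si$ be a bounding surface in $G$, and let $G_1\supset G_2\supset\cdots$ be finite index normal subgroups with trivial intersection. Put $\Si_i=Y/G_i$, and let $r_i$ be the rank of $H_1(\Si_i;\Q)\to H_1(G_i;\Q)$. If
$$\limsup_{i\to\infty}\frac{r_i}{b_1(\Si_i)}\geq\frac12,$$
then $\Si$ is extremal, and the conclusions of the Main Theorem hold.
\end{thm}

The first corollary extends the simultaneous uniformization theorem of Bers \cite{B}, which is the case of a surface group, to any ambient group.

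\begin{cor}\label{bers}
Let $S_+$ and $S_-$ be connected surfaces in $G$ of genus at least two, with the same class in $H_2(G;\Q)$. Assume that $r(S_\pm)=-\chi(S_\pm)$. Then they have the same genus. Moreover, for any conformal structures on them, some subgroup of $G$ is a Kleinian group whose conformal boundary consists of $S_+$ and the mirror image of $S_-$.
\end{cor}

Next, the Loop Theorem holds for extremal surfaces, and compact atoroidal fillings are unique.

\begin{cor}\label{loop}
Let $\Si$ be an extremal surface in a torsion-free group $G$.
\begin{enumerate}
\item A component of $\Si$ which is not $\pi_1$-injective contains an essential simple closed curve which is trivial in $G$.
\item If $G$ contains no fundamental group of a closed orientable surface of positive genus, then every component of $\Si$ bounds a handlebody which is $\pi_1$-injective in $G$.
\end{enumerate}
\end{cor}

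\begin{cor}\label{unique}
Let $\Si$ be an extremal surface in a torsion-free group $G$. Suppose that $\Si=\partial M$, that every component of $M$ satisfies the hypotheses of Theorem \ref{thurston}, and that $\iota$ extends to a map $M\to BG$ which is $\pi_1$-injective on each component. Then the blocks are the boundaries of the components of the induced covering of $M$. In particular $M$ is unique up to a homeomorphism which is the identity on $\Si$.
\end{cor}

Finally we have a criterion for freeness. Here $\Si_g$ is connected of genus $g$.

\begin{cor}\label{free}
Let $G$ be a nontrivial torsion-free quotient of $\pi_1(\Si_g)$ in which $[\Si_g]$ is rationally null-homologous. Then $b_1^{(2)}(G)\leq g-1$, with equality if and only if $G$ is free of rank $g$.
\end{cor}

Our method leaves the following question open.

\medskip
\noindent
{\bf Problem.} In the Main Theorem, are the groups $\rho(G_O)$ always geometrically finite?

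\section{Proof of the Uniformization Theorem}\label{unifproof}

Let $\cA$ be an admissible space on $Y$. For a form which is locally $\omega=a\,d\zeta+b\,d\bar\zeta$, with $\zeta=s+it$, put
$$J(\omega)=\tfrac i2\,\omega\wedge\bar\omega=(|a|^2-|b|^2)\,ds\wedge dt.$$
The map $J$ is continuous from $L^2$ to $L^1$, and $J(du)$ is the pull-back by $u$ of the area form of $\C$. By (A3) and continuity,
\begin{equation}\label{total}
\int_YJ(\omega)=0\quad\text{for all }\omega\in\cL.
\end{equation}

\begin{lemma}\label{area}
If $u\in\cA$ and $\psi\in C_c^\infty(\C)$, then $\int_Y\psi(u)J(du)=0$.
\end{lemma}

\begin{proof}
The function $\Psi(s+it)=\int_{-\infty}^s\psi(s'+it)\,ds'$ has bounded first derivatives, and
$$\psi(u)J(du)=d(\Psi\circ u)\wedge d(\operatorname{Im}u).$$
Now apply (A2) and (A3).
\end{proof}

\begin{lemma}\label{primitive}
Let $u_n\in\cA$ and $du_n\to\omega$ in $L^2(Y)$. On each component of $Y$ there are a function $v\in W^{1,2}_{loc}$ and constants $c_n$ such that $\omega=dv$ and $u_n-c_n\to v$ in $L^2_{loc}$.
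\end{lemma}

\begin{proof}
Exhaust the component by connected relatively compact smooth domains $U_1\subset U_2\subset\cdots$, and let $c_n$ be the mean of $u_n$ over $U_1$. By the Poincar\'e inequality, $u_n-c_n$ is a Cauchy sequence in each $W^{1,2}(U_k)$.
\end{proof}

\begin{lemma}\label{dbar}
For $\omega\in\cL$ we have $\|\omega^{0,1}\|^2=\frac12\|\omega\|^2$. The space $\cA$ is maximal if and only if the forms $\omega^{0,1}$, $\omega\in\cL$, are dense among the square integrable $(0,1)$-forms. In that case each such form equals $\omega^{0,1}$ for exactly one $\omega\in\cL$.
\end{lemma}

\begin{proof}
Equation (\ref{total}) says that $\|\omega^{1,0}\|=\|\omega^{0,1}\|$. So the map $\omega\mapsto\omega^{0,1}$ is injective with closed range.

Suppose that $\cA$ is maximal, and let $\beta$ be a $(0,1)$-form orthogonal to the range. Then $\beta\perp\cL$. Since $\beta$ is an eigenvector of the unitary operator $*$, also $\beta\perp{*\cL}$. Hence $\beta=0$.

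Conversely, $\omega^{0,1}$ is a linear combination of $\omega$ and $*\omega$. If the range is dense, then $\cL\oplus{*\cL}$ contains all $(0,1)$-forms, and by conjugation all $(1,0)$-forms.
\end{proof}

From now on $\cA$ is maximal. A \emph{polar part} at $p\in Y$ is a function $h=\kappa/\zeta$. Here $\zeta$ is a holomorphic coordinate centered at $p$, and $\kappa$ is smooth, is equal to $1$ near $p$, and has compact support in the domain of $\zeta$. Let $E_p$ be the space of meromorphic $1$-forms $\eta$ on $Y$ such that
$$\eta-c\,dh\in\cL\quad\text{for some }c\in\C.$$
The differential $dh$ is taken on $Y-\{p\}$. If $h'$ is another polar part at $p$, then $h-c'h'$ extends to a smooth function of compact support for some $c'\neq0$. So $E_p$ depends only on $p$ and $\cL$.

\begin{lemma}\label{pole}
The space $E_p$ is one dimensional. It is spanned by a form $\eta_p$ with $\eta_p-dh\in\cL$, whose only pole is at $p$.
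\end{lemma}

\begin{proof}
The form $\bar\partial h$ is smooth, has compact support, and vanishes near $p$. By Lemma \ref{dbar} there is $\omega\in\cL$ with $\omega^{0,1}=-\bar\partial h$. The form $\eta_p=\omega+dh$ is closed and of type $(1,0)$ on $Y-\{p\}$, so it is holomorphic there by Weyl's lemma. For the same reason $\omega$ is holomorphic near $p$. Thus $\eta_p$ is a nonzero element of $E_p$.

Any other element of $E_p$ differs from a multiple of $\eta_p$ by a $(1,0)$-form in $\cL$. Such a form is zero by Lemma \ref{dbar}.
\end{proof}

Let $Y_p$ be the union of the components of $Y$ on which $\eta_p$ does not vanish identically. The next proposition is the main step. The difficulty is that a form in $\cL$ determines its primitive only up to a separate constant on each component, whereas (A2) depends on these constants.

\begin{prop}\label{univalent}
There is an injective holomorphic map $z:Y_p\to\Ch$ with $dz=\eta_p$, whose image has full measure, such that $d(F\circ z)\in\cL$ for every smooth $F:\Ch\to\C$.
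\end{prop}

\begin{proof}
\emph{Step 1: removing the pole.} Let $Y_0$ be the component containing $p$. By Lemma \ref{primitive}, $\eta_p-dh$ is exact on $Y_0$. So $\eta_p=dz_0$ on $Y_0$, where $z_0$ is meromorphic with a single pole, which is simple and lies at $p$. For large $R$ there is a closed disc $\Delta$ about $p$ which $z_0$ maps bijectively onto $\{y\in\Ch:|y|\geq R\}$. Define
$$v_0=z_0\ \text{ on }Y_0-\Delta,\qquad v_0=R^2/\bar z_0\ \text{ on }\Delta.$$
The two formulas agree on $\partial\Delta$. The function $z_0-v_0-h$ is Lipschitz with compact support. Therefore the form $\theta$, equal to $dv_0$ on $Y_0$ and to $\eta_p$ on the other components, belongs to $\cL$.

\emph{Step 2: choosing the constants.} Take $u_n\in\cA$ with $du_n\to\theta$. After adding global constants we may assume that $u_n\to v_0$ in $L^2_{loc}(Y_0)$. Apply Lemma \ref{primitive} on each of the other components. Pass to a diagonal subsequence along which, on every component, the constants $c_n$ converge in $\Ch$ and the functions $u_n-c_n$ converge almost everywhere.

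Then $u_n$ converges almost everywhere to a map $v:Y\to\Ch$ with $v=v_0$ on $Y_0$. On each component, either $v$ is a primitive of $\theta$ or $v\equiv\infty$. Let $Y_\infty$ be the union of the components of the second kind.

\emph{Step 3: counting preimages.} Let $\psi\in C_c^\infty(\C)$, and put $\psi(\infty)=0$. Then $J(du_n)\to J(\theta)$ in $L^1$, and $\psi(u_n)\to\psi(v)$ boundedly and almost everywhere. Lemma \ref{area} gives
$$\int_{Y-Y_\infty}\psi(v)J(dv)=0.$$
On $\Delta$ the map $v$ is an orientation reversing diffeomorphism onto $\{|y|\leq R\}$. On the rest of $Y-Y_\infty$ it is holomorphic, and it is locally constant outside $Y_p$. Let $m(y)$ be the number of preimages of $y$ in $Y_p-Y_\infty-\Delta$. This function is integrable, since $J(\theta)$ is. The change of variables formula turns the last equation into
$$\int_\C\psi\,m=\int_{|y|\leq R}\psi.$$
As $\psi$ is arbitrary, $m$ is almost everywhere the characteristic function of $\{|y|\leq R\}$.

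It follows that $\int_{Y-Y_\infty}J(\theta)=\pi R^2-\pi R^2=0$. By (\ref{total}) the integral of $J(\theta)$ over $Y_\infty$ also vanishes. There $\theta=\eta_p$ is of type $(1,0)$, so $\eta_p=0$ on $Y_\infty$. Thus $Y_p$ is disjoint from $Y_\infty$.

Define $z=z_0$ on $Y_0$, and $z=v$ on the other components of $Y_p$. Almost every point of $\Ch$ has exactly one preimage under $z$. The map $z$ is open, because it is nonconstant on each component. If two points had the same image, then disjoint neighborhoods of them would have images meeting in a nonempty open set. Hence $z$ is injective.

\emph{Step 4: substitution.} Let $F:\Ch\to\C$ be smooth. On $\C$ its real derivative $DF$ is bounded and tends to zero at infinity; put $DF(\infty)=0$. By (A2) the forms $d(F\circ u_n)=DF(u_n)\,du_n$ lie in $\cL$. By dominated convergence they tend in $L^2(Y)$ to $DF(v)\,\theta$. This limit vanishes outside $Y_p$ and equals $d(F\circ v)$ on $Y_p$. Finally, $F\circ z-F\circ v$ is Lipschitz and is supported in $\Delta$. So $d(F\circ z)\in\cL$.
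\end{proof}

\begin{lemma}\label{mobius}
Let $z$ be as in Proposition \ref{univalent}. Let $q\in Y_p$, and let $T$ be a M\"obius transformation with $T(z(q))=\infty$. Then $d(T\circ z)$ spans $E_q$. In particular $Y_q=Y_p$.
\end{lemma}

\begin{proof}
Choose a smooth function $\kappa$ on $\Ch$ which is equal to $1$ near $z(q)$ and is supported in a small disc in $z(Y_p)$ where $T$ has no zero. Then $h=(\kappa T)\circ z$ is a polar part at $q$, and $F=(1-\kappa)T$ is smooth on $\Ch$. We have $d(T\circ z)-dh=d(F\circ z)\in\cL$.
\end{proof}

\begin{proof}[Proof of the Uniformization Theorem]
Since $p\in Y_p$, Lemma \ref{mobius} shows that the sets $Y_p$ form a partition of $Y$. These are the blocks. A \emph{chart} of a block $O$ is an injective holomorphic map $z:O\to\Ch$ such that $d(T\circ z)$ spans $E_q$ whenever $q\in O$ and $T$ is a M\"obius transformation with $T(z(q))=\infty$. Charts exist by Lemma \ref{mobius}, and the composite of a chart with a M\"obius transformation is a chart. These definitions involve only $\cL$ and the conformal structure, which proves (4).

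Let $z$ and $z'$ be charts of $O$, and fix $q\in O$. After composing with M\"obius transformations we may assume that $z(q)=z'(q)=\infty$. Then $dz$ and $dz'$ both span $E_q$. After an affine change, $dz'=dz$ on $O$ and $z'=z$ on the component of $q$. On any other component of $O$ we have $z'=z+b$ for a constant $b$.

Take $q'\neq q$ in the component of $q$, and put $a=z(q')=z'(q')$. The forms $dz/(z-a)^2$ and $dz'/(z'-a)^2$ both span $E_{q'}$, and they agree on the component of $q$. So they agree everywhere. This gives $(z-a)^2=(z+b-a)^2$, and $b=0$ because $z$ is not constant. Together with Proposition \ref{univalent} this proves (1).

Let $\cL'$ be the closed span in (2). By Proposition \ref{univalent} and (1), $\cL'\subset\cL$. Every smooth $(0,1)$-form on $\Ch$ is $\bar\partial F$ for some smooth $F$. So every smooth $(0,1)$-form with compact support in a block is the $(0,1)$-part of an element of $\cL'$. These forms span a dense subspace, and Lemma \ref{dbar} gives $\cL'=\cL$.

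By (2), the characteristic function of a union of blocks preserves $\cL$. Conversely, suppose that the characteristic function $1_{Y'}$ preserves $\cL$, and let $p\in Y'$. Then $1_{Y'}\eta_p$ is a nonzero element of $E_p$. Hence $Y_p\subset Y'$. This proves (3).
\end{proof}

\section{Proofs of the Main Theorem and Theorems \ref{recognition} and \ref{bgroups}}

\begin{proof}[Proof of the Main Theorem]
Fix a conformal structure on $\Si$. By Proposition \ref{basic} the space $\cA$ is admissible and maximal, so the Uniformization Theorem applies. The group $G$ preserves $\cL$, and therefore permutes the blocks.

The characteristic function of any union of components preserves both $\cB$ and $\cH$. So (1) follows from Proposition \ref{basic}(2) and part (3) of the Uniformization Theorem. In particular the blocks do not depend on the conformal structure.

Let $z$ be a chart of a block $O$. For $g\in G_O$ the map $z\circ g$ is another chart. So $z\circ g=\rho(g)\circ z$ for a unique M\"obius transformation $\rho(g)$, and $\rho$ is a homomorphism. The action of $G_O$ on $O$ is free and properly discontinuous, and $z$ is an open embedding. Hence $\rho$ is faithful, its image $H$ is discrete, and $z(O)\subset\Omega(H)$.

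If $x$ and $gx$ both lie in $O$, then $g\in G_O$. So $O/G_O$ is a union of components of $\Si$, and is compact. Its image in the Hausdorff space $\Omega(H)/H$ is closed, and therefore $z(O)$ is closed in $\Omega(H)$. It is also dense, since it has full measure. Thus $z(O)=\Omega(H)$, which proves (2).

Assume that $G$ is torsion free. The surfaces $O/G_O$, one for each orbit of blocks, make up $\Si$. So $\partial N=\Si$. The spaces $G\times_{G_O}(\mathbb H^3\cup\Omega(\rho(G_O)))$ form a principal $G$-bundle over $N$ which restricts to $Y$ over $\Si$. It has a classifying map extending $\iota$. On fundamental groups this map induces the inclusions $G_O\subset G$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{recognition}]
Assume (a). There is only one block, so $G$ is Kleinian and $N=N(G)$ is a model for $BG$ with boundary $\Si$. If $N$ were noncompact, then $H_3(N,\partial N;\Q)$ would vanish and $H_2(\Si;\Q)\to H_2(N;\Q)$ would be injective. This is impossible, because $\Si$ is bounding. So $N$ is compact.

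Assume (b). The surface is bounding, and we identify $Y$ with $\Omega(G)$ and use its conformal structure. For compact $K\subset\Omega(G)$, the classical convergence of the Poincar\'e series (see \cite{M2}, Chapter II) gives $\sum_g\sup_K|g'|^2<\infty$, where $|g'|$ is the spherical derivative. The chordal distance satisfies
$$d(gx,gy)=|g'(x)|^{1/2}|g'(y)|^{1/2}d(x,y).$$
Hence
\begin{equation}\label{diam}
\sum_{g\in G}\operatorname{diam}(gK)^2<\infty,
\end{equation}
whether or not $K$ lies in one component of $\Omega(G)$.

Let $F:\Ch\to\C$ be smooth. Fix $x_0\in Y$ and put $f(g)=F(gx_0)$. By (\ref{diam}) with $K=\{x_0,sx_0\}$, the function $f$ is a Dirichlet function. Now let $K$ contain one triangle $\sigma$ from each orbit, together with the points $\lambda(x)x_0$ for the vertices $x$ of these triangles. On $g\sigma$ we have $|F-\tilde f|\leq C\operatorname{diam}(gK)$. So $F-\tilde f$ is square integrable for the invariant metric. Its differential is square integrable by conformal invariance. Thus $F|_Y\in\cA$.

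Since $\bar\partial$ is surjective on $\Ch$, Lemma \ref{dbar} shows that $\cA$ is maximal. So $\Si$ is extremal. Let $T$ be a M\"obius transformation with its pole at $p\in Y$. As in the proof of Lemma \ref{mobius}, $dT\in E_p$. This form vanishes identically on no component, so $Y$ is a single block. Hence $\Si$ is indecomposable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bgroups}]
Containing $\Z\times\Z$ is a property shared by a group and its finite index subgroups. A $B$-group without $\Z\times\Z$ has a finite index subgroup $G=\pi_1(M)$, with $M$ as in the definition. Theorem \ref{thurston} applies to $M$, and by Theorem \ref{recognition} the surface $\partial M$ has the required properties.

Conversely, given $G$ and $\Si$, Theorem \ref{recognition} provides a compact orientable irreducible manifold $N(G)$ with boundary $\Si$. By hypothesis the boundary is incompressible and its components have genus at least two. A convex cocompact group has no parabolic elements, and so does not contain $\Z\times\Z$.
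\end{proof}

\section{Proofs of Theorem \ref{finite} and the corollaries}

\begin{proof}[Proof of Theorem \ref{finite}]
Every component of $Y$ has infinite stabilizer, so $b_0(\Si_i)/[G:G_i]\to0$. Hence $b_1(\Si_i)/[G:G_i]\to-\chi(\Si)$, and the hypothesis gives
$$\limsup_i\frac{r_i}{[G:G_i]}\geq-\frac{\chi(\Si)}2.$$

Using a mapping cylinder, choose a countable complex $BG$ with finite $1$-skeleton which contains $\Si$ as a subcomplex. Exhaust its $2$-skeleton by finite complexes $K_1\subset K_2\subset\cdots$, each containing $\Si$ and the $1$-skeleton. Let $Z_m$ be the module of $1$-cocycles of $K_m$ with coefficients in $\ell^2G$, and let $t_m$ be the dimension of the closure of its image in $\Hb^1_{(2)}(Y)$. The modules $Z_m$ decrease to the module $Z$ of cocycles of $BG$. So
$$0\leq t_m-r(\Si)\leq\dim_GZ_m-\dim_GZ\longrightarrow0.$$

For a finite pair $(K,\Si)$, the cohomology sequence shows that the rank of $H^1(K)\to H^1(\Si)$ is
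$$b_1(K)-b_1(K,\Si)+b_0(\Si)-b_0(K)+b_0(K,\Si).$$
This formula holds in each finite cover, and also with $L^2$-Betti numbers. By Lemma \ref{approx}, $t_m$ is therefore the limit of the normalized ranks for the covers of $(K_m,\Si)$ determined by the $G_i$. The map $H^1(G_i;\Q)\to H^1(\Si_i;\Q)$ factors through the cohomology of the cover of $K_m$, so the $i$-th of these ranks is at least $r_i$.

Hence $t_m\geq-\chi(\Si)/2$ for every $m$, and $r(\Si)\geq-\chi(\Si)/2$. Proposition \ref{basic} gives equality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bers}]
Let $\Si$ be the disjoint union of $S_+$ and of $S_-$ with reversed orientation. This surface is bounding, and
$$-\chi(S_\pm)=r(S_\pm)\leq r(\Si)\leq-\tfrac12\bigl(\chi(S_+)+\chi(S_-)\bigr).$$
So the genera agree and $\Si$ is extremal.

Suppose that the preimage of $S_+$ in $Y$ were a union of blocks. Then $L(\Si)=L(S_+)\oplus L(S_-)$, which has dimension $-\chi(\Si)$. This is a contradiction. So some block $O$ contains components lying over both surfaces. Then $O/G_O=\Si$, and the Main Theorem applies to $G_O$.
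\end{proof}

\begin{proof}[Proof of Corollary \ref{loop}]
Let $N$ be as in the Main Theorem. Part (1) is the Loop Theorem (\cite{He}, Chapter 4) applied to $N$.

For (2), cut $N$ along compressing discs for its boundary for as long as possible. The process stops because the boundary is compact. The pieces are irreducible and $\pi_1$-injective in $N$, and each of their boundary components is a sphere or a $\pi_1$-injective surface of positive genus. The hypothesis excludes the second case. So all the pieces are balls, and the components of $N$ are handlebodies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Let $H_j\subset G$ be the fundamental groups of the components $M_j$ of $M$, and let $Y_j$ be the boundary of the universal cover of $M_j$. Then $Y$ is the disjoint union of the translates $gY_j$, for $gH_j\in G/H_j$. By Theorems \ref{thurston} and \ref{recognition}, $\partial M_j$ is extremal and indecomposable in $H_j$. Let $\cL_j\subset L^2(Y_j)$ be the corresponding space, and let $\cL'\subset L^2(Y)$ be the Hilbert sum of all the translates of the $\cL_j$.

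Choose $\lambda$ so that it maps the vertices of $Y_j$ into $H_j$. A Dirichlet function on $G$ restricts to a Dirichlet function on each coset $gH_j$, so $\cL\subset\cL'$. Each of these two spaces is the orthogonal complement of its image under $*$. Hence $\cL=\cL'$, and the blocks are the sets $gY_j$.

If $M'$ is a second such manifold, then its components have the same boundaries, with the same coverings and the same groups $H_j$. Both manifolds are aspherical, so the identity of $\Si$ extends to a homotopy equivalence $M\to M'$. By Waldhausen's theorem (\cite{W}; \cite{He}, Theorem 13.6), a homotopy equivalence of Haken manifolds which restricts to a homeomorphism of the boundaries is homotopic, relative to the boundary, to a homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
Here $Y$ is connected. Choose a vertex $x_0$ with $\lambda(x_0)=1$. Each $sx_0$ is joined to $x_0$ by an edge path, so restriction of functions on the vertices to the orbit $Gx_0$ is bounded for the Dirichlet seminorms. Thus, if $f\circ\lambda$ is a limit of finitely supported functions, so is $f$. This says that $\iota^*$ is injective. So $r(\Si_g)=b_1^{(2)}(G)$, and Proposition \ref{basic} gives the inequality.

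A free group of rank $g$ has $b_1^{(2)}=g-1$. Conversely, assume equality. The surface is indecomposable because $Y$ is connected. By Theorem \ref{recognition}, $G=\pi_1(N)$ with $N$ compact and $\partial N=\Si_g$.

If $N$ is not a handlebody, then the cutting argument of Corollary \ref{loop} gives a closed orientable $\pi_1$-injective surface $S$ of positive genus in its interior. Since $\pi_1(\partial N)$ maps onto $G$, van Kampen's theorem shows that $S$ separates $N$, and that the side $N'$ away from $\partial N$ has $\pi_1(N')=\pi_1(S)$. Now $N'$ is aspherical, so $H_2(S)\to H_2(N')$ is an isomorphism. This is absurd, as $S=\partial N'$. So $N$ is a handlebody of genus $g$.
\end{proof}

\section{Examples of decomposable surfaces}\label{examples}

The first example shows that subgroups cannot be avoided in the Main Theorem, even when $\iota^*$ is injective.

\begin{exm}
Let $G$ be free on $a,b$, and let $H=\langle a^2,b^2\rangle$. Let $\Si$ be the boundary of a handlebody of genus two with fundamental group $H$.

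If a cocycle $c:G\to\ell^2G$ vanishes on $H$, then $(1+a)c(a)=0$ and $(1+b)c(b)=0$, so $c=0$. Since $H$ is not amenable, its first cohomology with coefficients in $\ell^2G$ is reduced. Hence restriction from $G$ to $H$ is injective. Restriction from $H$ to $\Si$ is injective as well, by the argument in the proof of Corollary \ref{free} applied to each coset.

So $r(\Si)=b_1^{(2)}(G)=1$, and $\Si$ is extremal. By Corollary \ref{unique} the block stabilizers are the conjugates of $H$, which has infinite index in $G$.
\end{exm}

\begin{exm}
Let $M$ be a manifold as in the definition of a $B$-group, and suppose that it contains an incompressible torus. Then $\partial M$ is extremal by Proposition \ref{half}. It is decomposable by Theorem \ref{recognition}. So for the boundaries of these manifolds, indecomposability is equivalent to the absence of $\Z\times\Z$.
\end{exm}

\begin{rem}
The limit set of a singly degenerate surface group has measure zero. By Remark \ref{converse}, its domain of discontinuity carries an invariant maximal admissible space. Thus the Uniformization Theorem alone cannot answer the Problem of Section \ref{statements}. A positive answer would have to make further use of the group $G$.
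\end{rem}

\end{document}
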